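\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\p{\partial}
\newcommand\db{\bar\partial}
\newcommand\Lie{\mathcal L}
\newcommand\g{\mathfrak g}
\newcommand\s{\mathfrak s}

\begin{document}

\title{\bf Universality of pseudoholomorphic mappings and Arnold's problem on numbers of moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the local theory of pseudoholomorphic mappings contains the theory of arbitrary holomorphic partial differential equations. For every system in $d\ge2$ independent variables we construct an almost complex manifold such that the solutions of the system correspond to the pseudoholomorphic immersions of a fixed model into it. For $d=2$ the model is six-dimensional. It follows that in every sufficiently large dimension no algorithm decides whether two polynomial almost complex structures are equivalent at a point, formally or locally. In every dimension $2n\ge4$ we also give two polynomial structures that are formally but not locally equivalent.

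We then count the moduli of the formal classification. Arnold asked whether the Poincar\'e series of a local classification problem is rational outside a set of infinite codimension. The answer is negative for almost complex structures in dimension at least $8$, and for vector fields in dimension at least $5$. In both cases there is a finite jet such that the series of every germ with this jet is a rational function plus a theta series.
\end{abstract}

\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}

An almost complex structure on a manifold is a field $j$ of endomorphisms of the tangent spaces with $j^2=-1$. A mapping $u:(L,j_L)\to(M,j_M)$ is called pseudoholomorphic (PH) if it satisfies the Cauchy--Riemann equation $u_*\circ j_L=j_M\circ u_*$. An invertible PH mapping is an equivalence. All our manifolds are germs at the origin, and all mappings between them preserve the origin. A mapping is \emph{local} if it is a $C^\infty$ germ and \emph{formal} if it is a formal power series.

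For $\dim L>2$ the Cauchy--Riemann equation is overdetermined. If the Nijenhuis tensors of both structures vanish, the Newlander--Nirenberg theorem \cite{NN} reduces it to complex analysis. The general case was taken up by Kruglikov \cite{K1}. He identified the first two obstructions to a formal solution, given by the tensors $N_j$ and $N^{(2)}_j$. He proposed to continue by prolongations and projections until a complete system of obstructions is reached, and he described a tree of formal normal forms. Much is now known in general position. A generic structure has no proper PH submanifolds of complex dimension greater than one \cite{K2}. At generic jets the differential invariants are finitely generated in the sense of Lie and Tresse, and their Poincar\'e series is rational \cite{KL,K3}.

Three questions arise as soon as the point is not assumed generic.
\begin{enumerate}
\item Is there an effective criterion for the existence of a formal equivalence, or of a formal PH immersion?
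\item Do the formal invariants of a real-analytic structure determine it locally?
\item Is the number of moduli of the $k$-jet a regular function of $k$?
\end{enumerate}
The third question is an instance of a problem of Arnold \cite[Problem 1994-24]{A}. He asked whether the generating series of these numbers is rational, in the usual local problems of analysis, for all germs outside a set of infinite codimension. Vector fields at a singular point are among the examples that he lists. The results of \cite{KL,K3} settle the case of generic jets, and the question for the remaining strata of finite codimension is discussed in \cite{K3}. As there, we count moduli by the codimension of the orbit.

We answer all three questions in the negative. The paper is organized as follows.

In chapter~1 we attach an almost complex structure to a finite collection of closed holomorphic two-forms, and we find all PH mappings between such structures. They belong to the class of Lie almost complex structures introduced in \cite{K1}.

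In section~2.1 we prove that this class is universal: every holomorphic system of differential equations is the equation for PH immersions of a fixed model (theorem~2). In section~2.2 we deduce that the equivalence and immersion problems are undecidable, already for one-parameter polynomial families of structures (theorem~3). The closest earlier result is that of Denef and Lipshitz \cite{DL}, who showed by means of Euler operators and Hilbert's tenth problem that solvability of partial differential equations in power series is undecidable. We borrow the use of Euler operators from them. To manage with two independent variables we encode Minsky's counter machines \cite{Mi}.

In chapter~3 we give polynomial structures on $\R^4$ that are formally but not locally equivalent (theorem~4). For smooth structures such pairs are obtained by flat perturbations \cite[remark 2]{K1}, but we know of no earlier analytic example. As in the theorem of Kossovskiy and Shafikov on real hypersurfaces \cite{KS}, the divergence comes from an ordinary differential equation with an irregular singular point.

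In chapter~4 we compute the numbers of moduli for all structures with a suitably prescribed finite jet (theorem~5). Up to a polynomial, these numbers can count the solutions of any Diophantine equation. This gives a negative answer to Arnold's question for almost complex structures in every dimension $2n\ge8$ (theorem~6). In the appendix we obtain the same answer for vector fields in every dimension $n\ge5$ (theorem~7). We do not treat two other examples on Arnold's list, Hamiltonian fields and smooth mappings. We also do not claim that the dimensions in theorems 3, 6 and 7 are the least possible.

Chapters 3 and 4 use only the first page of chapter~1 and definition~2, and the appendix is independent of the chapters on mappings.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Almost complex structures defined by closed two-forms and their mappings}

Let $j_0$ be the standard structure on $\C^n$ with coordinates $y_a$. Consider a tensor field $\mu=\sum\mu^a_b\,\p_{y_a}\otimes d\bar y_b$ with $\mu(0)=0$. The real tensor $\nu=\mu+\bar\mu$ anticommutes with $j_0$, and we put
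$$
j_\mu=(1+\nu)\,j_0\,(1+\nu)^{-1}.
$$
The $(0,1)$-vectors of $j_\mu$ are the vectors $\bar Z+\mu\bar Z$, where $Z$ is of type $(1,0)$ for $j_0$. Every germ $j$ with $j(0)=j_0$ equals $j_\mu$ for a unique $\mu$, and the $k$-jets of $j$ and $\mu$ determine each other. The Nijenhuis tensor vanishes on pairs of vectors of different types, and for $(0,1)$-fields it is given by
\begin{equation}\label{nij}
N_j(A,B)=-4\,[A,B]^{1,0}.
\end{equation}

All our constructions start from tensors of the form
\begin{equation}\label{mu}
\mu=\sum_\alpha Y_\alpha\otimes\bar\theta_\alpha ,
\end{equation}
where the $Y_\alpha$ are holomorphic vector fields and the $\theta_\alpha$ are holomorphic one-forms. If $\theta_\alpha(Y_\beta)=0$ for all $\alpha,\beta$, then $\nu^2=0$ and
\begin{equation}\label{poly}
j_\mu=j_0+2\nu j_0 .
\end{equation}
In this case polynomial data give a polynomial structure.

\begin{definition}
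Let $\theta=(\theta_1,\dots,\theta_s)$ be holomorphic one-forms on $(\C^p,0)$ that vanish at the origin. We denote by $M_\theta$ the space $\C^p\times\C^s$, with coordinates $(y,t)$, equipped with the structure $j_\mu$ for $\mu=\sum\p_{t_\alpha}\otimes\bar\theta_\alpha$.
\end{definition}

The $(1,0)$-forms of $M_\theta$ are spanned by $dy_a$ and $dt_\alpha-\bar\theta_\alpha$. Write $\theta_\alpha=\sum\theta_{\alpha a}dy_a$. Then the $(0,1)$-vectors are spanned by
$$
\p_{\bar t_\alpha}\qquad\text{and}\qquad
D_a=\p_{\bar y_a}+\sum_\alpha\overline{\theta_{\alpha a}}\,\p_{t_\alpha}.
$$
These fields commute with all $\p_{t_\beta}$ and $\p_{\bar t_\beta}$. If $\omega_\alpha=d\theta_\alpha$ has components $\omega_{\alpha,ab}$, then
\begin{equation}\label{comm}
[D_a,D_b]=\sum_\alpha\overline{\omega_{\alpha,ab}}\,\p_{t_\alpha}.
\end{equation}
Thus $N_j$ takes values in the fibres $y=\mathrm{const}$, and it vanishes when one argument is tangent to a fibre. In particular $N_j(\xi,N_j(\eta,\zeta))=0$, so $M_\theta$ is a Lie almost complex structure in the sense of \cite[section 6.2]{K1}.

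We treat local and formal mappings together. In the formal case a ``holomorphic function of $y$'' means a formal series in $y$ alone.

\begin{theorem}\label{maps}
Suppose that the forms $\omega_\alpha=d\theta_\alpha$ are linearly independent over $\C$, and let $\theta'$ be any other collection of forms as in definition~1. Then the PH mappings $M_\theta\to M_{\theta'}$ are exactly the mappings
\begin{equation}\label{form}
u(y,t)=\big(F(y),\ At+\overline{h(y)}+\kappa(y)\big),
\end{equation}
where $F,h,\kappa$ are holomorphic and vanish at the origin, $A$ is a constant matrix, and
\begin{equation}\label{cond}
F^*\theta'_\beta=\sum_\alpha\bar A_{\beta\alpha}\theta_\alpha+dh_\beta .
\end{equation}
Formulae \eqref{form} and \eqref{cond} define a PH mapping also when the $\omega_\alpha$ are dependent.
\end{theorem}

\begin{proof}
A mapping is PH if and only if it pulls back $(1,0)$-forms to $(1,0)$-forms. The mapping \eqref{form} pulls back $dy'$ to $dF$ and $dt'-\bar\theta'$ to $A(dt-\bar\theta)+d\kappa$. Hence it is PH.

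For the converse we first find the PH functions, that is, the functions annihilated by all $\p_{\bar t_\alpha}$ and $D_a$. The use of iterated commutators for this purpose is standard, compare \cite{Mu}.

\begin{lemma}\label{indep}
If $\phi_1,\dots,\phi_s$ are PH functions and $\sum\phi_\alpha\bar\omega_\alpha=0$, then all $\phi_\alpha$ vanish.
\end{lemma}

\begin{proof}
The field $D_a$ annihilates $\phi_\alpha$ and acts on functions of $\bar y$ as $\p_{\bar y_a}$. Therefore $\sum_\alpha\phi_\alpha\,\overline{\p^\gamma\omega_{\alpha,ab}}=0$ for all $a,b$ and all multi-indices $\gamma$. Since the $\omega_\alpha$ are independent, the vectors $(\p^\gamma\omega_{\alpha,ab}(0))_\alpha$ span $\C^s$. So $s$ of these equations form a linear system for the $\phi_\alpha$ whose matrix is invertible at the origin.
\end{proof}

\begin{lemma}\label{fun}
Every PH function on $M_\theta$ is a holomorphic function of $y$.
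\end{lemma}

\begin{proof}
If $\phi$ is PH, then so is $\phi_\alpha=\p_{t_\alpha}\phi$, and \eqref{comm} gives $\sum\phi_\alpha\bar\omega_\alpha=0$. By lemma~\ref{indep} the function $\phi$ does not depend on $t$. Then $\p_{\bar y_a}\phi=D_a\phi=0$.
\end{proof}

Now let $u=(F,G)$ be PH. The components of $F$ are PH functions, so $F=F(y)$ is holomorphic. The remaining equations are
$$
\p_{\bar t_\alpha}G_\beta=0,\qquad D_aG_\beta=\overline{(F^*\theta'_\beta)_a}.
$$
Their right-hand sides do not depend on $t$, so the derivatives $\p_{t_\alpha}G_\beta$ are PH functions. By lemma~\ref{fun} we have $G=A(y)t+G^0(y,\bar y)$ with a holomorphic matrix $A(y)$. The equations become
\begin{equation}\label{G0}
\db G^0+A(y)\,\bar\theta=\overline{F^*\theta'} .
\end{equation}
Applying $\db$ we get $A(y)\,\bar\omega=\overline{F^*d\theta'}$. Differentiation in $y_a$ gives $(\p_{y_a}A)\,\bar\omega=0$, and lemma~\ref{indep} shows that $A$ is constant. Hence the forms $F^*\theta'-\bar A\theta$ are closed, which is \eqref{cond}. By \eqref{G0} the difference $\kappa=G^0-\bar h$ is holomorphic.
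\end{proof}

\begin{example}
For $d\ge2$ let $H_d$ be the manifold $M_\theta$ over $\C^d$ given by the forms $z_a\,dz_b$, $a<b$. Their differentials are a basis of the space of constant two-forms. The manifold $H_2$ has real dimension six, and its $(1,0)$-forms are $dz_1$, $dz_2$ and $dt-\bar z_1d\bar z_2$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Universality of the Cauchy--Riemann equation and undecidability of the equivalence problem}

\section{Differential equations as immersion problems}

We write differential equations in Pfaffian form. For a mapping $g:\C^d\to\C^N$ and a form $\sigma$ on $\C^d\times\C^N$, we denote by $g^*\sigma$ the pull-back of $\sigma$ under $z\mapsto(z,g(z))$.

\begin{definition}
A \emph{system} is a finite collection $\sigma=(\sigma_i)$ of holomorphic one-forms on $(\C^d\times\C^N,0)$, with coordinates $(z,w)$. A \emph{solution} is a holomorphic or formal mapping $g$ such that $g(0)=0$ and $g^*\sigma_i=0$ for all $i$. A one-form is \emph{linear} if it equals $\sum w_b\,\eta_b(z)+\sum c_b(z)\,dw_b$, where the $\eta_b$ are one-forms on $\C^d$. A system is \emph{affine} if $\sigma_i=\lambda_i-f_i$, where the $\lambda_i$ are linear and the $f_i$ are one-forms on $\C^d$.
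\end{definition}

Any holomorphic equations $\Phi_i=0$ of order $r$, with the $r$-jet of the solution prescribed at one point, can be put in this form. One takes the derivatives up to order $r$ as the coordinates $w$, centred at the prescribed jet. The system consists of the contact forms and the forms $\Phi_i\,dz_1$. Inhomogeneous linear equations give affine systems.

Let $d\ge2$. To a system $\sigma$ we attach the manifold $M(\sigma)=M_{\theta'}$ over $\C^d\times\C^N$, where $\theta'$ consists of the forms
\begin{equation}\label{encode}
z_a\,dz_b\quad(a<b),\qquad z_1^2\sigma_i,\qquad z_1^3\sigma_i,\qquad z_1^2z_2\,\sigma_i .
\end{equation}

\begin{theorem}\label{univ}
{\rm(a)} The local (respectively, formal) PH immersions $H_d\to M(\sigma)$ are in one-to-one correspondence with the triples $(g,\varphi,\kappa)$ of holomorphic (respectively, formal) mappings, where
\begin{itemize}
\item $g$ is a solution of $\sigma$;
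\item $\varphi$ is an automorphism of $(\C^d,0)$ that preserves the space of constant two-forms;
\item $\kappa$ is an arbitrary mapping as in \eqref{form}.
\end{itemize}
In particular, an immersion exists if and only if $\sigma$ has a solution.

{\rm(b)} Let $\sigma=\lambda-f$ be affine. Then $M(\lambda)$ and $M(\sigma)$ are locally (respectively, formally) equivalent if and only if $\sigma$ has a holomorphic (respectively, formal) solution. A holomorphic solution gives a real-analytic equivalence.
\end{theorem}

\begin{proof}
(a) Let $u$ be a PH immersion, written in the form \eqref{form}. Since $u(0,t)=(0,At)$, the matrix $A$ is injective. By \eqref{cond} each $F^*d\theta'_\beta$ is a constant two-form, whose coefficients are the conjugates of the entries in the $\beta$-th row of $A$.

The differentials of the last three families in \eqref{encode} vanish at the origin. Hence their pull-backs vanish identically, and the corresponding rows of $A$ are zero. The remaining square block of $A$ is therefore invertible. This means that $\varphi=z\circ F$ induces an isomorphism of the space of constant two-forms. As $d\ge2$, the differential of $\varphi$ at the origin is invertible. Thus $F=(\mathrm{id},g)\circ\varphi$ for a unique mapping $g$.

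Put $\tau=z_1^2\,g^*\sigma_i$. We have seen that $\tau$, $z_1\tau$ and $z_2\tau$ are closed. It follows that $dz_1\wedge\tau=dz_2\wedge\tau=0$. So $\tau=0$, and $g$ is a solution.

Conversely, a triple $(g,\varphi,\kappa)$ defines the immersion $F=(\mathrm{id},g)\circ\varphi$. All the forms $F^*d\theta'_\beta$ are constant, so \eqref{cond} determines $A$ and $h$ uniquely. The matrix $A$ is injective, and hence \eqref{form} is a PH immersion.

(b) If $g$ is a solution of $\sigma$, the shear $F(z,w)=(z,w+g(z))$ satisfies $F^*\sigma_i=\lambda_i+g^*\sigma_i=\lambda_i$. By theorem~\ref{maps} the mapping $(y,t)\mapsto(F(y),t)$ is an equivalence $M(\lambda)\to M(\sigma)$. Conversely, the zero solution of $\lambda$ gives a PH immersion $H_d\to M(\lambda)$. Composing it with an equivalence we get a PH immersion into $M(\sigma)$, and (a) gives a solution of $\sigma$.
\end{proof}

\section{Absence of an effective criterion}

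We write $\N=\{0,1,2,\dots\}$.

\begin{theorem}\label{undec}
For every sufficiently large $n$ there are two families $j_a$, $j'_a$ of Lie almost complex structures on $\R^{2n}$ and a non-recursive set $S\subset\N$ with the following properties. The entries of $j_a$ and $j'_a$ are polynomials, with integer coefficients, in the coordinates and the parameter $a\in\N$, and:
\begin{itemize}
\item if $a\notin S$, then $j_a$ and $j'_a$ are real-analytically equivalent at the origin, and there is a real-analytic PH immersion $H_2\to(\R^{2n},j'_a)$;
\item if $a\in S$, then $j_a$ and $j'_a$ are not formally equivalent, and there is no formal PH immersion $H_2\to(\R^{2n},j'_a)$.
\end{itemize}
\end{theorem}

\begin{proof}
A two-counter machine has a finite set of states, among them an initial state $q_0$ and a final state $q_*$. A configuration is a triple $(q,m_1,m_2)$, where $q$ is a state and $m_1,m_2\in\N$. Each state $q\ne q_*$ carries one instruction, which concerns one counter $m_c$ and is of one of two types:
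\begin{itemize}
\item[(I)] add $1$ to $m_c$ and pass to a state $q'$;
\item[(T)] if $m_c=0$, pass to a state $q'$; otherwise subtract $1$ from $m_c$ and pass to a state $q''$.
\end{itemize}
By Minsky's theorem \cite{Mi} there is a machine for which the set $S$ of all $a$ such that the computation starting at $(q_0,a,0)$ reaches $q_*$ is not recursive. We fix such a machine.

Put $E_c=z_c\p_{z_c}-1$. This operator multiplies $z_1^{m_1+1}z_2^{m_2+1}$ by $m_c$. Consider the following linear equations for unknown functions $g_q$, $v_q$, $v$, $v'$ of $(z_1,z_2)$:
\begin{equation}\label{machine}
\begin{aligned}
&E_c(g_{q'}-z_cg_q)=0&&\text{for $q$ of type (I)},\\
&E_c(g_q-z_cg_{q''})=0,\quad g_q-g_{q'}=E_cv_q&&\text{for $q$ of type (T)},\\
&g_{q_*}=0,\\
&(1-z_1)\big(g_{q_0}-(E_1-a)v-E_2v'\big)=z_1z_2 .
\end{aligned}
\end{equation}

\begin{lemma}\label{halt}
If $a\in S$, then \eqref{machine} has no formal solution. If $a\notin S$, it has a holomorphic solution in which all the unknowns are divisible by $z_1z_2$.
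\end{lemma}

\begin{proof}
Given a formal solution, let $U(q,m_1,m_2)$ be the coefficient of $z_1^{m_1+1}z_2^{m_2+1}$ in $g_q$. Take $c=1$; the case $c=2$ is symmetric. The first line of \eqref{machine} gives
$$
U(q,m_1,m_2)=U(q',m_1+1,m_2).
$$
The second line gives
$$
U(q,m_1+1,m_2)=U(q'',m_1,m_2),\qquad U(q,0,m_2)=U(q',0,m_2).
$$
So $U$ is constant along every computation. By the third line it vanishes on the final configurations. Divide the last line by $1-z_1$ and take the coefficient of $z_1^{a+1}z_2$. This gives $U(q_0,a,0)=1$, and hence $a\notin S$.

Conversely, let $a\notin S$. Put $U=0$ on the configurations from which the machine reaches $q_*$, and $U=1$ on all others. Define
$$
g_q=\sum_{m_1,m_2\ge0}U(q,m_1,m_2)\,z_1^{m_1+1}z_2^{m_2+1}.
$$
The function $U$ is constant along computations. So for $q$ of type (I) the series $g_{q'}-z_cg_q$ contains only terms with $m_c=0$, and it is annihilated by $E_c$. The same holds for $g_q-z_cg_{q''}$ when $q$ is of type (T). In that case $g_q-g_{q'}$ contains no terms with $m_c=0$, and we obtain $v_q$ by dividing its coefficients by $m_c$.

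Finally, the series $g_{q_0}-z_1z_2/(1-z_1)$ has no term with $(m_1,m_2)=(a,0)$. We obtain $v'$ by dividing its terms with $m_2>0$ by $m_2$, and $v$ by dividing its other terms by $m_1-a$. All these series have bounded coefficients, so they converge.
\end{proof}

Write \eqref{machine}, with zero $1$-jet at the origin, as an affine system $\sigma_a=\lambda_a-f$. Let $j_a$ and $j'_a$ be the structures of $M(\lambda_a)$ and $M(\sigma_a)$. By \eqref{poly} they are polynomial with integer coefficients. Theorem~\ref{univ} and lemma~\ref{halt} give the assertions. To increase $n$, add coordinates $w_b$ that occur in none of the forms.
\end{proof}

\begin{corollary}
In every sufficiently large dimension the following holds for polynomial almost complex structures with integer coefficients. No algorithm decides formal equivalence or local equivalence at the origin. No algorithm decides the existence of a formal or a local PH immersion of $H_2$. Moreover, there is no computable function $k(a)$ such that, for the families of theorem~\ref{undec}, solvability of one of these problems in jets of order $k(a)$ implies its formal solvability.
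\end{corollary}

\begin{proof}
Only the last assertion needs an argument. Solvability in jets of a given order is the solvability of finitely many polynomial equations and inequalities over $\R$. This is decidable by Tarski's theorem \cite{T}. So a computable $k(a)$ would make $S$ recursive.
\end{proof}

\begin{remark}
In particular, the sequence of obstructions $N_j,N^{(2)}_j,\dots$ begun in \cite{K1} cannot be cut off at any finite order. This remains true when the dimension and the degree of the structures are fixed.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Formal and local equivalence in $\R^4$}

Theorem~\ref{univ}(b) turns an affine system whose formal solutions all diverge into a pair of real-analytic structures that are formally but not locally equivalent. The dimension of such a pair is large. In this chapter we reach dimension four. This is the least possible, since all structures on surfaces are locally equivalent.

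\begin{theorem}\label{div}
For every $n\ge2$ there are two polynomial almost complex structures on $\R^{2n}$ that are formally but not locally equivalent at the origin.
\end{theorem}

\begin{proof}
On $\C^n=\C\times\C\times\C^{n-2}$, with coordinates $(z,w,\zeta)$, put
\begin{align*}
V&=z^2\p_z+w\,\p_w, & \theta&=z^2dw-w\,dz,\\
V'&=z^2\p_z+(w-z)\,\p_w, & \theta'&=z^2dw-(w-z)\,dz .
\end{align*}
Let $j$ and $j'$ be the structures defined by $\mu=V\otimes\bar\theta$ and $\mu'=V'\otimes\bar\theta'$. Since $\theta(V)=\theta'(V')=0$, they are polynomial by \eqref{poly}.

Euler's equation
\begin{equation}\label{euler}
z^2g'=g-z
\end{equation}
has the unique formal solution $\hat g=\sum_{k\ge1}(k-1)!\,z^k$, which diverges. The formal mapping $F(z,w,\zeta)=(z,w+\hat g(z),\zeta)$ preserves $j_0$ and satisfies $F_*V=V'$ and $F^*\theta'=\theta$. So it is a formal equivalence from $j$ to $j'$.

To exclude local equivalences we compute the Nijenhuis tensor. For holomorphic fields $Z_1,Z_2$ we have
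$$
\big[\bar Z_1+\overline{\theta(Z_1)}\,V,\ \bar Z_2+\overline{\theta(Z_2)}\,V\big]
\equiv\overline{d\theta(Z_1,Z_2)}\,V
$$
modulo $(0,1)$-fields of $j$. The field $V$ is of type $(1,0)$ for $j$, and $d\theta=(1+2z)\,dz\wedge dw$ does not vanish near the origin. By \eqref{nij}, the image of $N_j$ at each point near the origin is spanned by $\operatorname{Re}V$ and $\operatorname{Im}V$. Since $d\theta'=d\theta$, the image of $N_{j'}$ is likewise spanned by $\operatorname{Re}V'$ and $\operatorname{Im}V'$.

Suppose that $u$ is a local equivalence from $j$ to $j'$. Then $u_*$ maps the image of $N_j$ onto the image of $N_{j'}$. Away from the origin, the tangent planes of the $z$-axis and of the $w$-axis coincide with the image of $N_j$. So $u$ maps these axes to two smooth real surfaces whose tangent planes, away from the origin, are the complex lines spanned by $V'$. By continuity all their tangent planes are $j_0$-invariant. Hence the two surfaces are smooth holomorphic curves.

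Both curves lie in $\{\zeta=0\}$, because $V'$ annihilates $\zeta$. Their tangent lines at the origin are different. So one of them is the graph $w=g(z)$ of a holomorphic function. The form $\theta'$ vanishes on this graph, which means that $g$ satisfies \eqref{euler}. This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\chapter{Numbers of moduli in the formal classification}

\section{Structures with a prescribed finite jet}

The group of $(k+1)$-jets of diffeomorphisms of $(\R^{2n},0)$ acts on the manifold of $k$-jets of almost complex structures at the origin.

\begin{definition}
The \emph{number of moduli} $m_k(j)$ is the codimension of the orbit of the $k$-jet of $j$. The \emph{Poincar\'e series} of $j$ is $P_j(t)=\sum_{k\ge0}m_k(j)\,t^k$.
\end{definition}

One also uses the series of the differences $m_k-m_{k-1}$. This multiplies $P_j$ by $1-t$ and does not affect rationality. If $\s_k$ is the Lie algebra of the stabilizer of the $k$-jet, then
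\begin{equation}\label{count}
m_k(j)=2n^2\binom{k+2n}{2n}-2n\left(\binom{k+1+2n}{2n}-1\right)+\dim_\R\s_k .
\end{equation}
We call a sequence \emph{regular} if it agrees with a polynomial in $k$ for all large $k$. The generating series of a regular sequence is rational. By the degree of a homogeneous tensor we mean the degree of its coefficients, and $O(r)$ stands for terms of degree at least $r$.

\begin{theorem}\label{moduli}
Let $\C^n=\C^d\times\C^N$ with $d\ge2$ and $N\ge1$. Let $\lambda_i$ be finitely many homogeneous polynomial one-forms that are linear in the sense of definition~2. Denote by $\g_r$ the space of homogeneous polynomial mappings $g:\C^d\to\C^N$ of degree $r$ for which all the forms $g^*\lambda_i$ are closed.

Then there are an integer $e\ge6$ and an $(e+1)$-jet of an almost complex structure on $\R^{2n}$ such that, for every $j$ with this jet, the sequence
$$
m_k(j)-2\dim_\C\g_{k+1-e}
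$$
is regular.
\end{theorem}

\begin{proof}
$1^\circ$. We construct the jet. Let $\mathcal W$ be a homogeneous basis of the space spanned by the closed two-forms
$$
d\lambda_i,\qquad dz_a\wedge dz_b,\qquad z_a\,dz_a\wedge dz_b\qquad(a\ne b).
$$
Put $\Omega=dz_1\wedge dz_2$. Take $e\ge6$ large, and form pairs $(Y_\alpha,\omega_\alpha)$ of three kinds:
\begin{itemize}
\item[(i)] a pair $(q\,\p_{w_1},\ \omega)$ for each $\omega\in\mathcal W$, with $\deg q=e-1-\deg\omega>0$;
\item[(ii)] a pair $(\p_{w_b},\ q\,\Omega)$ for each $b=1,\dots,N$, with $\deg q=e-1$;
\item[(iii)] a pair $(\p_{z_a},\ q\,\Omega)$ for each $a=1,\dots,d$, with $\deg q=e$.
\end{itemize}
Here $q$ stands for a monomial in $z_1,z_2$. Since $e$ is large, we can use different monomials for different pairs. Then the fields $Y_\alpha$ are linearly independent over $\C$, and so are the forms $\omega_\alpha$. All the $\omega_\alpha$ are closed, and we choose homogeneous holomorphic primitives $\theta_\alpha$ for them. Put
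$$
\mu_e=\sum_{\rm(i),(ii)}Y_\alpha\otimes\bar\theta_\alpha,\qquad
\mu_{e+1}=\sum_{\rm(iii)}Y_\alpha\otimes\bar\theta_\alpha .
$$
These tensors are homogeneous of degrees $e$ and $e+1$. We consider all structures $j=j_\mu$ with $\mu=\mu_e+\mu_{e+1}+O(e+2)$.

\begin{lemma}\label{sym}
Let $\xi$ be a homogeneous holomorphic vector field of degree $r\ge1$. The equations $[\xi,Y_\alpha]=0$ and $\Lie_\xi\omega_\alpha=0$ hold for all pairs of kinds {\rm(i)} and {\rm(ii)} if and only if $\xi=\sum g_b(z)\p_{w_b}$ with $g\in\g_r$. If in addition $[\xi,Y_\alpha]=0$ for the pairs of kind {\rm(iii)}, then $\xi=0$.
\end{lemma}

\begin{proof}
If $\xi$ preserves $dz_a\wedge dz_b$ and $z_a\,dz_a\wedge dz_b$, then $\xi(z_a)=0$. If it also commutes with all $\p_{w_b}$, then $\xi=\sum g_b(z)\p_{w_b}$. Every field of this form commutes with $q\,\p_{w_1}$ and $\p_{w_b}$, preserves all forms on $\C^d$, and satisfies $\Lie_\xi\, d\lambda_i=d(g^*\lambda_i)$. This proves the first assertion. If $\xi$ also commutes with all $\p_{z_a}$, then $g$ is constant, and so $g=0$.
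\end{proof}

$2^\circ$. We write down the equations of $\s_k$. Let $X=\xi+\bar\xi$ be a real vector field, where $\xi=\sum\xi^a\p_{y_a}$ need not be holomorphic and $y=(z,w)$. The $(1,0)$-forms of $j$ are $dy_a-\sum_c\mu^a_c\,d\bar y_c$, and its $(0,1)$-fields are $D_b=\p_{\bar y_b}+\sum_c\mu^c_b\,\p_{y_c}$. Evaluating the Lie derivatives of these forms along $X$ on these fields, we get the tensor $T(\xi)$ with components
$$
T^a_b=D_b\xi^a-X\mu^a_b-\sum_c\mu^a_c\,D_b\bar\xi^c .
$$
Thus $\s_k$ consists of the sums $\xi=\xi_1+\dots+\xi_{k+1}$, with $\xi_r$ homogeneous of degree $r$ in $(y,\bar y)$, for which $T(\xi)=O(k+1)$.

We sort the terms of $T$ by their order in $\mu$:
$$
T(\xi)=\db\xi-B(\mu,\xi)-C(\mu,\mu,\xi).
$$
Here $B$ and $C$ are multilinear over $\R$. On homogeneous arguments the degree of each of them is the sum of the degrees of the arguments minus one. For holomorphic $\xi$ the term $B(\mu,\xi)$ is the Lie derivative of the tensor $\mu$ along $X$. Therefore, for holomorphic $\xi$,
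\begin{equation}\label{dB}
\db B(Y_\alpha\otimes\bar\theta_\alpha,\xi)
=[\xi,Y_\alpha]\otimes\bar\omega_\alpha+Y_\alpha\otimes\overline{\Lie_\xi\omega_\alpha}.
\end{equation}
Suppose that $\xi$ is also homogeneous of degree $r\ge e+2$. The first term on the right has degree at most $e$ in $\bar y$, and the second has degree at least $r-1>e$ in $\bar y$. So in a vanishing sum of such expressions the first terms and the second terms vanish separately. Using the independence of the $\omega_\alpha$, the independence of the $Y_\alpha$, and lemma~\ref{sym}, we obtain
\begin{equation}\label{level}
\db B(\mu_e,\xi)=0\quad\Longleftrightarrow\quad\xi\in\g_r .
\end{equation}
Here and below we identify $g$ with $\sum g_b\p_{w_b}$.

$3^\circ$. Let $\s'_k$ be the subspace of all $\xi\in\s_k$ with $\xi=O(e+2)$. The quotient $\s_k/\s'_k$ is the image of $\s_k$ in the finite-dimensional space of $(e+1)$-jets of vector fields. Truncation maps $\s_{k+1}$ into $\s_k$, so these images decrease as $k$ grows, and they stabilize. Hence $\dim\s_k-\dim\s'_k$ is constant for large $k$.

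We claim that every $\xi\in\s'_k$ is $O(k+1-e)$. Otherwise its lowest nonzero component $\xi_r$ has $e+2\le r\le k-e$. The components of $T(\xi)$ of degrees $r-1$ and $r$ show that $\xi_r$ and $\xi_{r+1}$ are holomorphic. The term $C$ is $O(r+2e-1)$. So the components of degrees $r+e-1$ and $r+e\le k$ give
$$
\db\xi_{r+e}=B(\mu_e,\xi_r),\qquad
\db\xi_{r+e+1}=B(\mu_e,\xi_{r+1})+B(\mu_{e+1},\xi_r).
$$
Apply $\db$ to both equations. By \eqref{level} the first one gives $\xi_r\in\g_r$. In the second one we use \eqref{dB} and keep the terms of degree at most $e$ in $\bar y$:
$$
\sum_{\rm(i),(ii)}[\xi_{r+1},Y_\alpha]\otimes\bar\omega_\alpha
+\sum_{\rm(iii)}[\xi_r,Y_\alpha]\otimes\bar\omega_\alpha=0 .
$$
The forms $\omega_\alpha$ of all three kinds together are independent. So $\xi_r$ commutes with the fields of kind (iii), and lemma~\ref{sym} gives $\xi_r=0$. This proves the claim.

$4^\circ$. Let $k\ge2e+1$. For $\xi=\xi_{k+1-e}+\dots+\xi_{k+1}$ the condition $T(\xi)=O(k+1)$ reads
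$$
\db\xi_r=0\quad(k+1-e\le r\le k),\qquad
\db\xi_{k+1}=B(\mu_e,\xi_{k+1-e}).
$$
By the $\db$-Poincar\'e lemma for homogeneous polynomials and by \eqref{level}, the last equation is solvable if and only if $\xi_{k+1-e}\in\g_{k+1-e}$. Its solution is unique up to a holomorphic field. Therefore
$$
\dim_\R\s'_k=2\dim_\C\g_{k+1-e}+2n\sum_{r=k+2-e}^{k+1}\binom{r+n-1}{n-1}.
$$
The last sum is a polynomial in $k$. Together with $3^\circ$ and \eqref{count}, this proves the theorem.
\end{proof}

\section{Arnold's problem and Diophantine equations}

The coefficients of a rational series satisfy a linear recurrence with constant coefficients from some point on. So a series with infinitely many nonzero coefficients and arbitrarily long runs of zero coefficients is not rational. This applies to the theta series
$$
\Theta(t)=\sum_{l\ge1}t^{\,l^2}.
$$

\begin{theorem}\label{arnold}
For every $n\ge4$ there are a finite jet of an almost complex structure on $\R^{2n}$ and an integer $c\ge0$ such that every $j$ with this jet has
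$$
P_j(t)=R(t)+4t^c\,\Theta(t)
$$
with a rational function $R$. In particular, the structures with irrational Poincar\'e series contain a set of finite codimension.
\end{theorem}

\begin{proof}
We apply theorem~\ref{moduli} with $d=2$, $N=n-2$ and the forms
\begin{align*}
\lambda_1&=w_1\,dz_1+w_2\,dz_2,\\
\lambda_2&=z_1^2(z_1w_1-3z_2w_2)\,dz_2-z_1z_2(z_1w_1+z_2w_2)\,dz_1,
\end{align*}
together with $w_b\,dz_1$ and $w_b\,dz_2$ for $b\ge3$.

Let $g\in\g_r$ with $r\ge1$. The last forms give $g_b=0$ for $b\ge3$. The form $g^*\lambda_1$ is closed if and only if $g_1=\p_{z_1}h$ and $g_2=\p_{z_2}h$ for a homogeneous polynomial $h$ of degree $r+1$. For a monomial $h=z_1^az_2^b$ we find
\begin{align*}
d(g^*\lambda_2)&=\big((a+2)(a-3b)+(b+1)(a+b)\big)\,z_1^{a+1}z_2^b\,dz_1\wedge dz_2\\
&=\big((a-b+2)^2-(a+b+4)\big)\,z_1^{a+1}z_2^b\,dz_1\wedge dz_2 .
\end{align*}
Hence $\dim\g_r$ is the number of pairs $(a,b)\in\N^2$ with $a+b=r+1$ and $(a-b+2)^2=r+5$. There are none unless $r+5=l^2$ with $l\ge3$. In that case there are exactly two:
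$$
(a,b)=\Big(\frac{l^2\pm l-6}2,\ \frac{l^2\mp l-2}2\Big).
$$
So $m_k(j)$ is the sum of a regular sequence and the sequence that equals $4$ for $k=l^2+e-6$ and $0$ otherwise. This is the assertion, with $c=e-6$.
\end{proof}

\begin{remark}
The same irregularity appears if moduli are counted inside the stratum of all structures whose $(e+1)$-jet lies in the orbit of the constructed one. This stratum has constant codimension, so the count changes only by a constant. For Riemannian metrics nothing similar can happen. There the stabilizers of the jets form a decreasing sequence of closed subgroups of the orthogonal group, and the Poincar\'e series of every germ is rational.
\end{remark}

The parabola in the last proof can be replaced by any Diophantine set.

\begin{corollary}
Let $Q$ be a nonconstant polynomial in $d\ge2$ variables with integer coefficients. Let $\nu_Q(r)$ be the number of its zeros $m\in\N^d$ with $|m|=m_1+\dots+m_d=r$. From $Q$ one can compute a dimension, an integer $e$ and an $(e+1)$-jet with rational coefficients such that $m_k(j)-2\nu_Q(k+1-e)$ is regular for every $j$ with this jet. No algorithm decides, for the jets obtained in this way, whether the Poincar\'e series is rational.
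\end{corollary}

\begin{proof}
Write $Q=\sum Q_\gamma m^\gamma$, and take coordinates $w_\gamma$ for $|\gamma|\le\deg Q$. Let $1_a$ denote the $a$-th unit multi-index. Consider the homogeneous linear forms
$$
\Big(\sum_\gamma Q_\gamma w_\gamma\Big)dz_1,\qquad
z_1\cdots z_d\Big(dw_\gamma-\sum_aw_{\gamma+1_a}\frac{dz_a}{z_a}\Big)\quad(|\gamma|<\deg Q).
$$
Let the $\lambda_i$ be these forms and their products with $z_1$ and with $z_2$. As in the proof of theorem~\ref{univ}, all $g^*\lambda_i$ are closed if and only if they all vanish. This means that $g_\gamma=(z\p_z)^\gamma g_0$ and $Q(z_1\p_{z_1},\dots,z_d\p_{z_d})\,g_0=0$. Hence $\dim\g_r=\nu_Q(r)$, and theorem~\ref{moduli} applies. Its construction is effective over the rationals.

For the last assertion, replace $Q$ by the polynomial
$$
Q(m)^2+\big(|m|+a+b-(|m|+a)^2\big)^2
$$
in the variables $(m,a,b)$. At each of its zeros the sum of the variables is a square. If $Q$ has a zero in $\N^d$, then all large squares occur; otherwise none does. So the Poincar\'e series is rational if and only if $Q$ has no zero in $\N^d$. This is undecidable by Matiyasevich's theorem \cite{Ma}.
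\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\chapter{Numbers of moduli of vector fields}

Here we apply the counting method of chapter~4 to one of Arnold's own examples. Let $K=\R$ or $\C$, and let $v$ be a vector field on $K^n$ that vanishes at the origin. We define $m_k(v)$ as the codimension over $K$ of the orbit of the $k$-jet of $v$, in the space of $k$-jets of such fields, under the $k$-jets of diffeomorphisms that fix the origin. The space and the group have the same dimension. Hence $m_k(v)=\dim\s_k$, where $\s_k$ is the space of polynomial fields $X$ of degree at most $k$ with $X(0)=0$ and $[X,v]=O(k+1)$.

Let $n\ge5$. We use the coordinates $y=(z_1,z_2,w_1,w_2)$ and $x_1,\dots,x_{n-4}$. Let $E$ be the Euler field in the variables $y$, and put
\begin{align*}
Y_0&=w_1^2(z_1\p_{z_1}+z_2\p_{z_2})+w_1w_2(z_1\p_{z_1}-z_2\p_{z_2})+w_1w_2^2\,\p_{w_1},\\
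Y&=w_1^5E+z_1^3Y_0,\qquad h=w_1^4+w_2^4 .
\end{align*}
Choose real numbers $\kappa_1=1,\kappa_2,\dots,\kappa_{n-4}$ that are linearly independent over $\mathbb Q$, and put $\Lambda=\sum\kappa_ix_i\p_{x_i}$.

\begin{theorem}\label{vf}
Every vector field $v$ with the $6$-jet $\Lambda+h\,x_1\p_{x_1}+Y$ satisfies
$$
\sum_{k\ge0}m_k(v)\,t^k=R(t)+2t^7\,\Theta(t)
$$
with a rational function $R$. In particular, the vector fields with irrational Poincar\'e series contain a set of finite codimension.
\end{theorem}

\begin{proof}
$1^\circ$. The given $6$-jet commutes with the linear part $\Lambda$. By the Poincar\'e--Dulac theorem, a formal change of coordinates that preserves this jet makes $v$ commute with $\Lambda$. So we may assume that
$$
v=\tilde Y(y)+\sum_i\big(\kappa_i+h_i(y)\big)\,x_i\p_{x_i},
$$
where $\tilde Y=Y+O(7)$, $h_1=h+O(6)$, and $h_i=O(6)$ for $i\ge2$.

On $k$-jets the operator $\operatorname{ad}v$ preserves the eigenspaces of $\operatorname{ad}\Lambda$, and it is invertible on those with nonzero eigenvalue. Thus $\s_k$ consists of the fields $X=Z(y)+\sum g_i(y)\,x_i\p_{x_i}$ of degree at most $k$, with $Z(0)=0$, such that
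\begin{equation}\label{stab}
[Z,\tilde Y]=O(k+1),\qquad Zh_i-\tilde Yg_i=O(k).
\end{equation}
Let $\s'_k$ be the subspace where $X=O(7)$. As in step $3^\circ$ of theorem~\ref{moduli}, the difference $\dim\s_k-\dim\s'_k$ is constant for large $k$.

$2^\circ$. We claim that $Y$ annihilates no nonzero homogeneous polynomial in $y$ of degree $r\ge1$, and that it commutes with no nonzero homogeneous field $Z(y)$ of degree $r\ge7$. Grade functions and fields by their weight with respect to $z_1\p_{z_1}+z_2\p_{z_2}$. The two terms of $Y$ have weights $0$ and $3$. Passing to the component of lowest weight, we may replace $Y$ by $w_1^5E$. For functions the claim is then clear. For fields we have
$$
[w_1^5E,Z]=(r-1)\,w_1^5Z-5w_1^4\,Z(w_1)\,E .
$$
Suppose that this vanishes. Applying it to $w_1$ gives $(r-6)Z(w_1)=0$. So $Z(w_1)=0$, and then $Z=0$.

$3^\circ$. Let $k$ be large and $X\in\s'_k$. By $2^\circ$ the first condition in \eqref{stab} is equivalent to $Z=O(k-4)$. Then $Zh_i=O(k)$ for $i\ge2$, and $Zh_1=Z_{k-4}h+O(k)$. Here subscripts on $Z$ denote homogeneous components, and $Z_{k-4}h$ has degree $k-1$. By $2^\circ$ again, the remaining conditions in \eqref{stab} are equivalent to
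$$
g_i=O(k-5)\quad(i\ge2),\qquad g_1=O(k-6),\qquad Z_{k-4}h=Yg,
$$
where $g$ is the component of $g_1$ of degree $k-6$. Hence $\dim\s'_k$ is a polynomial in $k$ minus the rank of the map $(Z_{k-4},g)\mapsto Z_{k-4}h-Yg$.

The polynomials $Z_{k-4}h$ fill the part of degree $k-1$ of the ideal $I=(w_1^3,w_2^3)\subset K[y]$. The dimension of this part is regular in $k$. Modulo $I$ we have $Yg\equiv z_1^3Y_0g$, and $z_1$ is not a zero divisor in $K[y]/I$. Let $\rho(r)$ be the rank of the map $g\mapsto Y_0g \bmod I$ on homogeneous polynomials of degree $r$. We conclude that $m_k(v)+\rho(k-6)$ is regular.

$4^\circ$. It remains to compute $\rho(r)$ for $r\ge3$. For a monomial $z_1^az_2^b$ put $\alpha=a+b$ and $\beta=a-b$. Then
$$
Y_0\big(z_1^az_2^b\,\phi(w)\big)=z_1^az_2^b\,\big(\alpha w_1^2+\beta w_1w_2+w_1w_2^2\,\p_{w_1}\big)\phi .
$$
So the map splits into blocks indexed by $(a,b)$ and by the degree of $\phi$, which it raises by two.
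\begin{itemize}
\item For $\deg\phi=0$ we have $1\mapsto\alpha w_1^2+\beta w_1w_2$ with $\alpha=r>0$. This gives $r+1$ blocks of rank one.
\item For $\deg\phi=1$ we have $\alpha=r-1$, and modulo $I$
$$
w_1\mapsto\beta\,w_1^2w_2+w_1w_2^2,\qquad
w_2\mapsto\alpha\,w_1^2w_2+\beta\,w_1w_2^2 .
$$
This gives $r$ blocks. Their rank is two, except that it is one when $\beta^2=\alpha$.
\item For $\deg\phi=2$ the target is spanned by $w_1^2w_2^2$, and $w_2^2\mapsto\alpha w_1^2w_2^2$ with $\alpha=r-2>0$. This gives $r-1$ blocks of rank one.
\item For $\deg\phi\ge3$ the image lies in $I$.
\end{itemize}
The equations $a+b=r-1=(a-b)^2$ have two solutions in $\N^2$ if $r-1=l^2$, namely $a,b=(l^2\pm l)/2$ in either order. Otherwise they have none. Thus $\rho(r)=4r-2$ if $r-1$ is a square, and $\rho(r)=4r$ otherwise.

Therefore $m_k(v)$ is the sum of a regular sequence and the sequence that equals $2$ for $k=l^2+7$ and $0$ otherwise.
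\end{proof}

\end{document}
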